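\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Existence and optimal size of separating sets]
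{Existence and optimal size of separating sets in complex analytic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bi-Lipschitz, separating set, Rees valuation, metric tangent cone}

\begin{abstract}
A reduced equidimensional complex analytic germ has a separating set if
and only if its maximal ideal has more than one Rees valuation. We find
the exact order of the least area with which two of these valuations can
be separated. It has the form $r^\sigma|\log r|^\kappa$ and is given by a
minimax formula on a resolution. We also identify the metric tangent cone
with an explicit affine variety, whose components correspond to the Rees
valuations. The dimension and the singular locus are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)\subset(\C^N,0)$ be a reduced complex analytic germ of pure
dimension $n\ge2$. A \emph{separating set} of $X$ is a subset of
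$(2n-1)$--density zero whose removal leaves at least two components of
positive $2n$--density. The existence of such a set is a bi-Lipschitz
invariant of the inner metric, and it prevents an isolated singularity
from being metrically conical.

Birbrair, Fernandes and Neumann \cite{BFN} found two sufficient
conditions. An isolated weighted homogeneous surface singularity in
$\C^3$ with weights $w_1\ge w_2>w_3$ has a separating set if its section
by $\{z=0\}$ is reducible \cite[Theorem 3.1]{BFN}. A germ also has one if
its tangent cone is disconnected by a subcone of real codimension at
least two \cite[Theorem 5.5]{BFN}. Neither condition is necessary. For
semialgebraic separating sets they gave a criterion in terms of the
metric tangent cone of Bernig and Lytchak \cite{BL}, which leaves that
cone to be computed.

For normal surfaces the existence question is answered by the thick-thin
decomposition of Birbrair, Neumann and Pichon \cite{BNP}, whose thick
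pieces correspond to the exceptional curves of the normalized blow-up.
Cherik \cite{Ch} treats surfaces with non-isolated singularities. In
higher dimension we know of further sufficient conditions and examples,
due to Fernandes \cite{Fe} and Neumann \cite[Appendix]{BFGO}, and of a
homological reformulation by Birbrair, Fernandes and Grandjean
\cite{BFG}.

Let $F_1,\dots,F_\rho$ be the components of the exceptional divisor of
the normalized blow-up of $0$. Their valuations are the Rees valuations
of the maximal ideal $\mm$. Our main result (Theorem \ref{th:main}) says
first that \emph{$X$ has a separating set if and only if $\rho\ge2$, and
$\rho$ is the largest number of pieces of positive density into which a
set of $(2n-1)$--density zero can cut $X$}. The cutting set is not assumed
to be subanalytic, rectifiable or even closed.

The theorem also says how small a separating set can be. To a divisor on
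a resolution we attach the number $(a+b)/m$. Here $m$ is the order of
$\mm$ along it, and $a$ and $b$ are the logarithmic orders of the
$n$--forms and $(n-1)$--forms coming from $\C^N$. These numbers assign a
function $\varphi_p(r)=r^{\sigma(p)}|\log r|^{\kappa(p)}$ to each point
$p$ of the exceptional fibre. We prove that \emph{the least area, in the
ball of radius $r$, of a set separating $F_i$ from $F_j$ has the exact
order
$$\max_\gamma\ \min_{p\in\gamma}\ \varphi_p(r),$$
where $\gamma$ runs over the paths from $F_i$ to $F_j$ in the exceptional
fibre of a suitable resolution}. So $\rho$ and all these orders are
invariant under arbitrary inner bi-Lipschitz homeomorphisms. The number
$a$ is the Mather log discrepancy, whose role in computing volumes is
known; see \cite{Gr,Ra}. The main point here is the lower bound, which
has to hold for every possible cut.

Next we show (Theorem \ref{th:cone}) that \emph{the metric tangent cone
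of $X$ is the spectrum of the graded algebra of Lejeune-Jalabert and
Teissier}. It is thus a complex affine variety with $\rho$ components.
For normal surfaces a complex structure on this cone was found in
\cite[Theorem 9.1]{BNP}.

The last section makes these results explicit. For weighted homogeneous
surfaces in $\C^3$, \emph{the two conditions of \cite{BFN} account for
all the germs with a separating set} (Theorem \ref{th:wh}). The Brieskorn
germ with exponents $p_0\le\dots\le p_n$ has a separating set exactly
when $p_1<p_2$ and $\gcd(p_0,p_1)>1$, and the least area is then of order
$r^{2n-2+p_2/p_1}$. Logarithms cannot occur for surfaces, but they do
occur for threefolds (Example \ref{ex:log}).

\section{Separating sets and Rees valuations}

We write $B_r$ for the closed ball of radius $r$ about $0$ and $\HH^k$
for Hausdorff outer measure. The signs $\lesssim$ and $\asymp$ mean
inequality and equality up to positive constant factors, for all small
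$r$. For any subset $Y\subset X$ put
$$|Y|_r=\HH^{2n-1}(Y\cap B_r).$$

\begin{definition}
A set $Y\subset X$ is \emph{thin} if $|Y|_r=o(r^{2n-1})$. A set
$A\subset X$ is \emph{fat} if $\HH^{2n}(A\cap B_r)\gtrsim r^{2n}$. A thin
set $Y$ is \emph{separating} if $(X\cap B_\epsilon)\setminus Y$ has at
least two fat connected components for some small $\epsilon$.
\end{definition}

This is the definition of \cite{BFN}, without the requirements that $Y$
be rectifiable and the link connected. We do not consider the variant
mentioned there in which $Y$ only separates a neighborhood of itself.

Let $\nu\colon X'\to X$ be the normalized blow-up of $\mm$, and let
$F=\nu^{-1}(0)=F_1\cup\dots\cup F_\rho$. The map $x\mapsto[x]$ extends to
$g\colon X'\to\PP^{N-1}$, and $g|_F$ is finite. Let $F^*$ be the set of
points of $F$ at which $X'$ and $F$ are smooth and $g|_F$ is an
immersion, and which are not in the closure of
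$\nu^{-1}(\Sing X\setminus\{0\})$. Its complement in $F$ is analytic of
dimension at most $n-2$, so each $F_i^*=F_i\cap F^*$ is connected.

Let $L_i$ be the normal bundle of $F_i^*$ with the zero section removed.
It is a connected $2n$--manifold, on which we fix a Riemannian metric.
Let $e$ be a smooth tubular neighborhood map for $F_i^*$, and let $m_i$
be the order of $\mm$ along $F_i$. For compact $K\subset L_i$ and small
$r$ put
$$\psi_r(\xi)=\nu\bigl(e(r^{1/m_i}\xi)\bigr),\qquad K(r)=\psi_r(K).$$

\begin{lemma}\label{le:thick}
The following hold for small $r$.
\begin{enumerate}
\item On a neighborhood of $K$, the map $\psi_r/r$ is an embedding which
is bounded and changes lengths of tangent vectors by bounded factors,
uniformly in $r$.
\item Given a compact $Q\subset F_i^*$ and $0<c<c'$, there are a
neighborhood $W$ of $Q$ in $X'$ and a compact $K\subset L_i$ with
$\nu(W)\cap(B_{c'r}\setminus B_{cr})\subset K(r)$.
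\item Given $\eta>0$, there are compact sets $K_i\subset L_i$ such that
the $K_i(r)$ cover $X\cap B_r$ up to a set of volume at most $\eta r^{2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In local coordinates with $F=\{z=0\}$ we have $\nu=z^{m_i}H(z,w)$ with
$H\ne0$. Then $\psi_r/r$ converges in $C^1$ to
$(z,w)\mapsto z^{m_i}H(0,w)$, which is an immersion for $z\ne0$ because
$g|_F$ is one. Also $\nu$ is injective over the smooth part of
$X\setminus\{0\}$. This gives (1), and (2) follows from
$|\nu|\asymp|z|^{m_i}$.

For (3), let $V\ni0$ be the cone over $g(F\setminus F^*)$, so that
$\dim_\C V\le n-1$. By (2), the points of $X\cap B_r$ at distance at
least $\delta r$ from $V$ are covered by suitable $K_i(r)$. Choose
unitary coordinates such that all coordinate projections $X\to\C^n$ are
finite. By Wirtinger's formula, the volume of the remaining set is the
sum of the volumes of its projections, counted with multiplicity. The
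multiplicities are bounded. After scaling by $1/r$, each projection lies
in the $\delta$--neighborhood of a fixed compact null set, the projection
of $V\cap B_2$. So it suffices to take $\delta$ small.
\end{proof}

\begin{proposition}\label{pr:bulk}
Let $Y$ be thin and $\epsilon$ small. There are components
$A_1,\dots,A_\rho$ of $(X\cap B_\epsilon)\setminus Y$, not necessarily
distinct, such that for every compact $K\subset L_i$ there is a constant
$C$ with
\begin{equation}\label{eq:bulk}
\HH^{2n}(K(r)\setminus A_i)\le C\,r\,|Y|_{Cr}\quad\text{for small }r.
\end{equation}
The $A_i$ are fat, and the union of the other components has density zero.
\end{proposition}

\begin{proof}
We need a linear form of \cite[Lemma 2.6]{BFN}. Let $Z$ be any subset of
the cube $[0,1]^{2n}$. Join two points $x,y$ of the cube by changing
their coordinates one at a time. The $k$--th segment can meet $Z$ only if
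$(y_1,\dots,y_{k-1},x_{k+1},\dots,x_{2n})$ lies in the $k$--th projection
of $Z$. So the path misses $Z$ for all pairs outside a Borel set of
measure at most $2n\HH^{2n-1}(Z)$. By Fubini's theorem some connected set
disjoint from $Z$ fills the cube up to this measure.

Call $K\subset L_i$ a \emph{block} if it is a finite union of closed
coordinate cubes whose interiors have connected union. Every compact set
lies in a block. If $\HH^{2n-1}(Z)$ is small, the large connected sets in
overlapping cubes meet. Hence some connected subset of $K\setminus Z$
fills $K$ up to measure $C\HH^{2n-1}(Z)$. Apply this to
$Z=K\cap\psi_r^{-1}(Y)$. By Lemma \ref{le:thick}(1) we get a component
$A(K,r)$ satisfying \eqref{eq:bulk}, whose right side is $o(r^{2n})$.

Let $K'$ be any block containing $\lambda K$ for all
$\lambda\in[\frac12,1]$. Then $K(r')\subset K'(r)$ for
$r'\in[\frac r2,r]$, so $A(K,r')=A(K',r)$ for small $r$. Thus $A(K,r)$ is
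eventually constant in $r$, and its value $A_i$ does not depend on $K$.
The last assertion follows from Lemma \ref{le:thick}(1) and (3).
\end{proof}

We say that the thin set $Y$ \emph{separates $F_i$ from $F_j$} if
$A_i\ne A_j$ for some $\epsilon$, and hence for all smaller ones. By the
proposition, $Y$ is a separating set if and only if it separates some
pair.

\section{The size of a separating set}

Let $\pi\colon\widetilde X\to X$ be a resolution and $D=\bigcup D_k$ a
simple normal crossing divisor on it. We assume that $\pi$ embeds
$\widetilde X\setminus D$ in the smooth part of $X$, and that
$\mm\OO_{\widetilde X}=\OO(-\sum m_kD_k)$ with $m_k\ge0$. We work with
germs along $E=\pi^{-1}(0)$. A \emph{stratum} is a connected component of
an intersection of some of the $D_k$. Local coordinates $(z,w)$ are
always chosen so that $D=\{z_1\cdots z_t=0\}$. The map $\pi$ factors
through $X'$, and we let $D_1,\dots,D_\rho$ be the strict transforms of
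$F_1,\dots,F_\rho$.

Write the forms $\pi^*dx_I$, where $dx_I=\bigwedge_{i\in I}dx_i$, in the
logarithmic frame $dz_k/z_k$, $dw_l$. Let $\fa$ be the ideal generated by
their coefficients for $|I|=n$, and $\fb$ the corresponding ideal for
$|I|=n-1$. Put
$$a_k=\ord_{D_k}\fa,\qquad b_k=\ord_{D_k}\fb,\qquad
\sigma_k=\frac{a_k+b_k}{m_k}.$$
Always $a_k\ge1$, and $\sigma_k=\infty$ if $m_k=0$. We write $z^a$ for
$\prod z_k^{a_k}$, and similarly $z^b$ and $z^m$.

At a general point of a component $D_k\subset E$ we have $\pi=z^{m_k}H$
and $d\pi=z^{m_k}(m_kH\,dz/z+dH)$. So $a_k\ge nm_k$ and
$b_k\ge(n-1)m_k$. Both are equalities exactly when $[H]$ has rank $n-1$
on $D_k$. Hence
\begin{equation}\label{eq:rees}
\sigma_k=2n-1\ \text{ for }k\le\rho,\qquad
\sigma_k>2n-1\ \text{ for }k>\rho.
\end{equation}

Call an ideal \emph{essentially monomial} if it equals $\OO(-M)\fc'$,
where $M$ is a divisor supported on $D$ and the zero set of the ideal
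$\fc'$, called the \emph{residual set}, contains no stratum. We say $\pi$
is \emph{adapted} if $\fa$ and $\fb$ are essentially monomial and
$D_1,\dots,D_\rho$ are pairwise disjoint. An \emph{elementary blow-up} is
the blow-up of some $D_k\cap D_l$, with $D$ replaced by its preimage. The
next lemma uses the monomial saturation of an ideal, as in \cite{ATW}.

\begin{lemma}\label{le:mon}
A coherent ideal $\fc$ with nowhere dense zero set becomes essentially
monomial after finitely many elementary blow-ups, and stays so after
further ones. Adapted resolutions exist, and stay adapted under
elementary blow-ups.
\end{lemma}

\begin{proof}
An elementary blow-up maps each stratum onto a stratum, so it preserves
essentially monomial ideals. It pulls logarithmic frames back to
logarithmic frames, so the new $\fa$ and $\fb$ are the pull-backs of the
old ones.

Let $\bar\fc$ be the smallest ideal containing $\fc$ which is stable
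under logarithmic vector fields. It is coherent by noetherianity, and its
formation commutes with elementary blow-ups. Being stable under all
$z_k\partial_{z_k}$ and $\partial_{w_l}$, it is locally generated by
monomials in $z$. Ideals generated by such monomials can be made
principal by elementary blow-ups \cite{Go}, and finitely many charts
cover $E$. So we may assume $\bar\fc=\OO(-M)$, and then
$\fc=\OO(-M)\fc'$. If $\fc'$ lay in the ideal $I$ of a stratum, the
stable ideal $\OO(-M)I$ would contain $\bar\fc$, which is false.

To get an adapted resolution, apply this to $\fa$ and $\fb$, and then
blow up the intersections $D_i\cap D_j$ for $i<j\le\rho$.
\end{proof}

For $p\in E$ let $\sigma(p)$ be the least $\sigma_k$ among the components
through $p$, and let $\kappa(p)+1$ be the number of those components that
attain it. Put $\varphi_p(r)=r^{\sigma(p)}|\log r|^{\kappa(p)}$. This
function enters through the standard estimate, in coordinates centered
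at $p$,
\begin{equation}\label{eq:int}
\int_{0<|z_k|<\delta,\ |z^m|\le r}|z^{a+b}|\,
\prod_k\frac{d|z_k|}{|z_k|}\ \asymp\ \varphi_p(r).
\end{equation}
The finitely many functions $\varphi_p$ are totally ordered by
$\lesssim$. The set of points of $E$ where $\varphi_p$ is at least a
given one is a union of strata. For distinct $i,j\le\rho$ define
$$\varphi_{ij}=\max_\gamma\ \min_{p\in\gamma}\ \varphi_p,$$
where $\gamma$ runs over the paths in $E$ from $D_i$ to $D_j$. If there
is no such path, that is, if $F_i$ and $F_j$ come from different
irreducible components of $X$, put $\varphi_{ij}=0$.

\begin{theorem}\label{th:main}
Let $(X,0)$ be a reduced complex analytic germ of pure dimension $n\ge2$,
and compute $\varphi_{ij}$ on any adapted resolution.
\begin{enumerate}
\item There is a closed subanalytic thin set $Y$ which separates $F_i$
from $F_j$ and has $|Y|_r\lesssim\varphi_{ij}(r)$.
\item Every thin set $Y$ which separates $F_i$ from $F_j$ has
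$|Y|_r\gtrsim\varphi_{ij}(r)$.
\item Either $\varphi_{ij}=0$, or $\varphi_{ij}=r^\sigma|\log r|^\kappa$
with $\sigma>2n-1$ rational and $0\le\kappa\le n-2$.
\end{enumerate}
The largest number of fat components left by a thin set is $\rho$. In
particular, $X$ has a separating set if and only if $\rho\ge2$.
\end{theorem}

\begin{example}
For a normal surface, $\sigma_k=2+q_k$, where $q_k$ is the inner rate of
the exceptional curve $D_k$ (see \cite{BFP,Ra}). The least area is then
of order $r^{2+q}$, where $q$ is the minimum, over chains of curves from
$D_i$ to $D_j$, of the largest inner rate in the chain.
\end{example}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part (2) is proved in the next section. A path from $D_i$ to $D_j$ must
leave the disjoint union $D_1\cup\dots\cup D_\rho$. So by \eqref{eq:rees}
either $\varphi_{ij}=0$ or its exponent exceeds $2n-1$.

Let $E^+$ be the set of $p\in E$ where $\varphi_p$ is of strictly larger
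order than $\varphi_{ij}$. It is a union of strata and contains $D_i$ and
$D_j$. By the definition of $\varphi_{ij}$, its connected component
$E_i^+$ containing $D_i$ misses $D_j$. Choose a real analytic function
$u$ on $\widetilde X$ with $u<0$ on $E_i^+$ and $u>1$ on
$E^+\setminus E_i^+$. By Sard's theorem there is $c\in(0,1)$ such that
$\Sigma=\{u=c\}$ is smooth and transverse to all strata. Put
$$Y=\pi(\Sigma\cup D)\cap B_\epsilon .$$

The set $\pi(D)$ has real dimension at most $2n-2$ and does not
contribute to $|Y|_r$. Near a point $p\in\Sigma\cap E$, transversality
makes $\Sigma$ a graph: one of the real coordinates
$\operatorname{Re}w_l$, $\im w_l$ is a smooth function of $z$ and of the
others. The area element of $\pi|_\Sigma$ is bounded by a constant times
the sum of the absolute values of the forms
$\pi^*(dx_I\wedge d\bar x_J)|_\Sigma$ with $|I|+|J|=2n-1$. These forms
vanish unless $\{|I|,|J|\}=\{n,n-1\}$. In that case their coefficients
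with respect to $d\log|z_k|$, $d\arg z_k$ and the differentials of the
remaining real coordinates are $O(|z^{a+b}|)$. Since $|\pi|\asymp|z^m|$,
\eqref{eq:int} shows that a neighborhood of $p$ contributes
$O(\varphi_p(r))$ to $|Y|_r$. By compactness, and because $\Sigma$ misses
$E^+$,
\begin{equation}\label{eq:upper}
|Y|_r\ \lesssim\ \max_{p\in\Sigma\cap E}\varphi_p(r)\ \lesssim\
\varphi_{ij}(r),
\end{equation}
an empty maximum being zero. In particular $Y$ is thin.

The function $u$ descends to a continuous function on
$(X\cap B_\epsilon)\setminus Y$ which omits the value $c$. If
$K\subset L_i$ is a small cube over a general point of $F_i$, then
$\pi^{-1}(K(r))$ tends to $D_i$. So $u<c$ on $A_i$, and likewise $u>c$ on
$A_j$. This proves (1).

If $\varphi_{ij}\ne0$, then (2) and \eqref{eq:upper} give
$\varphi_{ij}=\varphi_p$ for some $p\in\Sigma\cap E$. By transversality
$p$ lies on at most $n-1$ components of $D$, which proves (3). Finally,
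the union of the sets $Y$ for all pairs leaves $\rho$ fat components, and
by Proposition \ref{pr:bulk} no thin set leaves more.
\end{proof}

If $X$ is algebraic we may take $\pi$ algebraic and $u$ a Nash function.
The optimal order is then attained by a semialgebraic set.

\begin{corollary}
A germ of homeomorphism $f$ between two such germs which is bi-Lipschitz
for the inner metrics induces a bijection between their Rees valuations,
and this bijection preserves the functions $\varphi_{ij}$.
\end{corollary}

\begin{proof}
As in \cite[Propositions 2.3 and 2.4]{BFN}, the pancake decomposition
shows that inner and outer Hausdorff measures are comparable, and so are
inner and outer distances to $0$. Hence $f$ preserves fatness and
$|f(Y)|_r\lesssim|Y|_{Cr}$, and the same holds for $f^{-1}$. Choose a
thin $Y_0$ such that both $Y_0$ and $f(Y_0)$ separate all pairs. Then $f$
matches their fat components, which gives the bijection. For any thin
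$Y$, the $i$--th fat component for $Y\cup Y_0$ lies in the $i$--th fat
components for both $Y$ and $Y_0$. So $Y$ separates a pair exactly when
$f(Y)$ separates the corresponding pair. Now apply (1) and (2).
\end{proof}

\section{The lower bound}

We prove Theorem \ref{th:main}(2). Assume that $\varphi=\varphi_{ij}$ is
not zero, and fix a thin set $Y$ and an $\epsilon$ with $A_i\ne A_j$. As
in the length-area method, we bound the area of $Y$ by finding many paths
that it has to meet. Each path will consist of the lifts of two straight
segments under a linear projection.

By the definition of $\varphi$ there is a chain of strata
$W_0\supset D_i$, $W_1$, \dots, $W_t\supset D_j$ contained in $E$, such
that consecutive ones meet and $\varphi_p\gtrsim\varphi$ on all of them.

\begin{lemma}\label{le:chain}
Such a chain still exists, for the same $\varphi$, after an elementary
blow-up.
\end{lemma}

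\begin{proof}
Blow up $D_k\cap D_l$, where $\sigma_k\le\sigma_l$, and call the new
divisor $D_0$. As $\fa$ and $\fb$ are essentially monomial, the numbers
$m,a,b$ of $D_0$ are the sums of those of $D_k$ and $D_l$. So
$\sigma_0\le\sigma_l$. The strict transform $D_k'$ maps isomorphically
onto $D_k$. For a stratum $W$ of the chain, let $W'$ be its preimage in
$D_k'$ if $W\subset D_k$, and its whole preimage otherwise. The sets $W'$
are connected unions of strata, and consecutive ones meet. Each point of
$W'$ lies on the strict transforms of all components containing $W$,
except that $D_l$ may be replaced by $D_0$. So $\varphi_p\gtrsim\varphi$
on $W'$.
\end{proof}

\subsection*{A projection}
Let $\ell\colon\C^N\to\C^n$ be a generic linear map of norm at most $1$.
Then $|\ell(x)|\asymp|x|$ on $X$. The map $\ell|_X$ is finite, and it is
an unramified covering off a hypersurface $\Delta=\{h=0\}$ which contains
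$0$ and $\ell(\Sing X)$. It lifts to a finite map from $X'$ to the
blow-up of $0\in\C^n$. Over a point of
$\Omega=\PP^{n-1}\setminus\PP(T_0\Delta)$ this lift is a normal cover
branched only along a smooth divisor, so it has the local form
$(z,w)\mapsto(z^m,w)$. Thus
\begin{equation}\label{eq:omega}
\text{the points of $F$ over $\Omega$ lie in $F^*$.}
\end{equation}

Let $\theta\in\C^n\setminus T_0\Delta$ be a generic unit vector. With
$dy=dy_1\wedge\dots\wedge dy_n$, put
$$\alpha=(\ell\pi)^*dy,\qquad\beta=(\ell\pi)^*(\iota_\theta dy).$$
On each stratum, $z^{-a}\pi^*dx_I$ is generically nonzero as a
logarithmic form for some $|I|=n$, and so is $z^{-b}\pi^*dx_J$ for some
$|J|=n-1$. By genericity of $\ell$ and $\theta$, neither $z^{-a}\alpha$
nor $z^{-b}\beta$ vanishes identically on any stratum. This persists
under elementary blow-ups.

By Weierstrass preparation in the variable $s$,
$$h(y+s\theta)=\text{unit}\cdot\sum_{k=0}^dc_k(y)s^k,
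\qquad c_d=1,\quad c_0\not\equiv0.$$
We ignore the $c_k$ that vanish identically and regard the others as
functions on $\widetilde X$. For $k_1<k<k_2$ consider the quotient
\begin{equation}\label{eq:quot}
c_k^{\,k_2-k_1}\big/\bigl(c_{k_1}^{\,k_2-k}\,c_{k_2}^{\,k-k_1}\bigr).
\end{equation}
By Lemmas \ref{le:mon} and \ref{le:chain} we may assume that the ideals
$(c_k)$ are essentially monomial, and also the ideal generated by the
numerator and denominator of each quotient. Let $R$ be the union of their
residual sets and of the zero sets of $z^{-a}\alpha$ and $z^{-b}\beta$.
Off $R$, each $c_k$ is locally a monomial times a unit, and each quotient
\eqref{eq:quot} is a holomorphic map to $\PP^1$. Since $R$ is analytic
and contains no stratum, the set $S=(W_0\cup\dots\cup W_t)\setminus R$ is
connected.

Let $\widehat X\to\widetilde X$ be the real oriented blow-up of the
components of $D$, with local coordinates $|z_k|$, $\arg z_k$, $w$. This
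map is proper with connected fibres, so the preimage $\widehat S$ of $S$
is connected. A \emph{sector} at $\hat p\in\widehat S$ is a small
coordinate box around $\hat p$ with the points over $D$ removed. We also
regard sectors as subsets of $X$.

\begin{lemma}\label{le:roots}
Let $\hat p\in\widehat S$. As $x\to\hat p$ in a sector, the arguments of
the roots of $\sum c_k(x)s^k$ have only finitely many limit values.
\end{lemma}

\begin{proof}
The roots are nonzero, since $c_0(x)\ne0$. Take a sequence of points
$x\to\hat p$ and of roots $s$; we pass to subsequences freely. The terms
$T_k=c_ks^k$, divided by the largest of their absolute values, converge.
The limits have sum zero, so at least two are nonzero. Let $k_1<k_2$ be
the first and last such indices. Choose $\lambda$ with
$\lambda^{k_2-k_1}=c_{k_1}/c_{k_2}$ and write $s=\lambda u$. Then
$u^{k_2-k_1}=T_{k_2}/T_{k_1}$, so $u$ has a finite nonzero limit $u_0$.

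For $k_1<k<k_2$ we have $T_k/T_{k_1}=\gamma_ku^{k-k_1}$, where
$\gamma_k^{k_2-k_1}$ is the quotient \eqref{eq:quot}. So $\gamma_k$ has a
finite limit $\gamma_k^0$, for which $\hat p$ leaves finitely many
possibilities. As
$$1+\sum_{k_1<k<k_2}\gamma^0_k\,u_0^{k-k_1}+u_0^{k_2-k_1}=0,$$
there are finitely many possibilities for $u_0$. Finally,
$\arg(c_{k_1}/c_{k_2})$ extends continuously to $\hat p$, so
$\arg\lambda$ has finitely many limit values.
\end{proof}

\subsection*{A point from which two components are visible}
Let $\hat p\in\widehat S$, and let $J\subset S^1$ be a short closed arc
missing these limit values. Let $\Gamma\subset\C^n$ be a pointed closed
convex cone which has $J\theta$ in its interior and meets $T_0\Delta$
only at $0$. For small $s_0$, the convex set
$(\Gamma\cap B_{2s_0})\setminus\{0\}$ misses $\Delta$, so its preimage in
$X$ is a disjoint union of \emph{sheets} mapped homeomorphically onto it.
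In $X'$, a sheet accumulates on a compact connected subset of $F$. By
\eqref{eq:omega} this lies in a single $F_k^*$, and we call $k$ the
\emph{type} of the sheet. Fix $\Lambda$ such that $y+sv\in\Gamma$
whenever $v\in J\theta$ and $s\ge\Lambda|y|$.

By Lemma \ref{le:roots} there is a sector $U$ at $\hat p$ such that, for
$x\in U$ and $v\in J\theta$, the segment $\ell(x)+sv$, $0\le s\le s_0$,
misses $\Delta$. Let $x_v(s)$ be its lift to $X$ starting at $x$. It
depends continuously on $(x,v,s)$, and $U\times J$ is connected. So, if
$U$ is small, all the points $x_v(s)$ with $\Lambda|x|\le s\le s_0$ lie
on one sheet. We say that $\hat p$ \emph{sees} $F_k$ if there are
$J,\Gamma,s_0,U$ for which the segments miss $\Delta$ and this sheet has
type $k$. Every point of $\widehat S$ sees some $F_k$, and the set of
points that see a given $F_k$ is open.

We claim that a point $\hat p$ over a general point of $D_i$ sees $F_i$.
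As $x\to\hat p$, the vector $\ell(x)/|\ell(x)|$ tends to some
$y_0\notin T_0\Delta$. The line $y_0+\C\theta$ meets $T_0\Delta$ in a
finite set, so $y_0+\R_{\ge0}v$ misses $T_0\Delta$ for some
$v\in J\theta$. For $x$ near $\hat p$, the directions of all the points
$\ell(x)+sv$ then stay in a compact subset of $\Omega$. By
\eqref{eq:omega}, for small $s_1$ the path $x_v|_{[0,s_1]}$ stays close
to a fixed compact subset of the disjoint union $F^*=\bigcup F_k^*$. It
starts near $F_i^*$, so it ends near $F_i^*$. Its end is on the sheet
once $\Lambda|x|\le s_1$, so the sheet has type $i$. The same argument
applies to $D_j$.

It follows that \emph{some $\hat p\in\widehat S$ sees two divisors $F_k$
and $F_l$ with $A_k\ne A_l$}. Otherwise, sending a point to $A_k$ when it
sees $F_k$ would define a locally constant function on the connected set
$\widehat S$ taking both values $A_i$ and $A_j$. Fix such a $\hat p$,
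lying over $p\in S$, and a sector $U$ that serves for both $F_k$ and
$F_l$.

\subsection*{Counting segments}
Use the coordinates $\zeta=(\log z,w)$ on $U$, and let $\mu$ be
$|z^{a+b}|$ times Lebesgue measure in $\zeta$. However small $U$ is,
\eqref{eq:int} gives
\begin{equation}\label{eq:mass}
\mu(U\cap B_r)\asymp\varphi_p(r)\gtrsim\varphi(r).
\end{equation}

Consider the data by which $\hat p$ sees $F_k$. Write
$\alpha=f\,d\zeta_1\wedge\dots\wedge d\zeta_n$, and let
$V=\sum V_q\,\partial/\partial\zeta_q$ be the lift to $U$ of the constant
vector field $\theta$. Then $\beta=\iota_V\alpha$. Since $p\notin R$, the
function $f/z^a$ is a unit at $p$, and so is $fV_q/z^b$ for some $q$.
Thus $\arg V_q$ extends continuously to $\hat p$. We can therefore choose
$\tau\in J$ and shrink $U$ so that $|\im(\tau V_q)|\gtrsim|V_q|$ on $U$.

Put $v=\tau\theta$, and let $P\colon\C^n\to v^\perp\cong\R^{2n-1}$ be the
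real orthogonal projection. The volume form of $v^\perp$ pulls back under
$P\ell$ to $|f|^2$ times the contraction of the volume form in $\zeta$
with $\tau V$. So on each slice $\{\im\zeta_q=\text{const}\}$ of $U$ the
map $P\ell$ has Jacobian
$$|f|^2\,|\im(\tau V_q)|\ \gtrsim\ |z^{a+b}|.$$
In particular its fibres on the slices are discrete. They form a bounded
subanalytic family, because $P\ell$ is analytic in polar coordinates near
the closure of $U$, so their cardinalities are bounded. The coordinate
$\im\zeta_q$ is an argument of some $z$--coordinate or the imaginary part
of some $w$--coordinate, so its range is bounded. Apply the area formula
on each slice and integrate over this range. For every $Z\subset v^\perp$
we obtain
\begin{equation}\label{eq:flux}
\mu\bigl(U\cap(P\ell)^{-1}Z\bigr)\le C\,\HH^{2n-1}(Z).
\end{equation}

Choose $C'$ such that $x_v(s)\in B_{C'r}$ for $x\in U\cap B_r$ and
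$s\le(\Lambda+3)r$, and put $Z_r^1=P\ell(Y\cap B_{C'r})$. For
$y\in v^\perp$ with $|y|\le r$, let $I_y$ be the lift to our sheet of the
segment $y+[(\Lambda+1)r,(\Lambda+2)r]\,v$. Let $Z_r^2$ be the set of
those $y$ for which $I_y$ misses $A_k$. By Lemma \ref{le:thick}(2), all
the $I_y$ lie in $K(r)$ for a fixed compact $K\subset L_k$. Hence
$$r\,\HH^{2n-1}(Z^2_r)\le\HH^{2n}\bigl(\ell(K(r)\setminus A_k)\bigr)
\le\HH^{2n}(K(r)\setminus A_k).$$
By \eqref{eq:bulk}, the set $Z_r=Z_r^1\cup Z_r^2$ therefore satisfies
$\HH^{2n-1}(Z_r)\lesssim|Y|_{Cr}$ for some $C$.

Let $x\in U\cap B_r$ with $y=P\ell(x)\notin Z_r$. The path $x_v(s)$,
$0\le s\le(\Lambda+3)r$, projects to $y$, so it misses $Y$. It contains
$I_y$, so it meets $A_k$. For small $r$ it lies in $B_\epsilon$, and we
conclude that $x\in A_k$. By \eqref{eq:flux},
$$\mu\bigl((U\cap B_r)\setminus A_k\bigr)\lesssim|Y|_{Cr}.$$
After shrinking $U$ again, the same holds for $A_l$. As $A_k$ and $A_l$
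are disjoint, adding the two estimates gives
$\mu(U\cap B_r)\lesssim|Y|_{Cr}$. Together with \eqref{eq:mass} and
$\varphi(r/C)\asymp\varphi(r)$, this proves Theorem \ref{th:main}(2).
\qed

\section{The metric tangent cone}

Let $v_i=\ord_{F_i}/m_i$ and $\bar v=\min_iv_i$ on $\OO=\OO_{X,0}$. We
use the following facts from \cite{LT} and \cite[Chapter 10]{HS}. One has
$\bar v(f)=\lim_k\ord_\mm(f^k)/k$; no $v_i$ can be omitted from the
minimum; and $\bar v(f)\ge k/M$ if and only if $f^M$ is integral over
$\mm^k$. Fix a common multiple $M$ of $m_1,\dots,m_\rho$ and put
$$\mathcal R=\bigoplus_{k\in\Z}\{\bar v\ge k/M\}\,s^{-k}
\subset\OO[s,s^{-1}],\qquad
G=\mathcal R/s\mathcal R=\bigoplus_{t\ge0}\{\bar v\ge t\}/\{\bar v>t\}.$$
The graded algebra $G$ is the one studied in \cite{LT}. The ring
$\mathcal R$ is integral over $\OO[s,x_1/s^M,\dots,x_N/s^M]$, hence
finite over it, since $\OO$ is reduced and excellent.

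The kernels of the maps from $G$ to the graded rings of the $v_i$ are
prime. Their intersection is zero and none of them can be omitted. So
$T=\Spec G$ is a reduced affine variety with $\rho$ irreducible
components. The classes of the $x_k/s^M$ define a finite map
$q\colon T\to\C^N$. Let $d_T(y,y')$ be the infimum of the lengths of
$q\circ\gamma$, for $\gamma$ a path in $T$ from $y$ to $y'$.

\begin{theorem}\label{th:cone}
Let $d_X$ be the inner metric. As $t\to0$, the spaces $(X,d_X/t,0)$
converge to $(T,d_T,0)$ in the pointed Gromov--Hausdorff sense. Thus the
metric tangent cone of $X$ is the affine variety $T$, and $X$ has a
separating set if and only if this variety is reducible.
\end{theorem}

\begin{proof}
The algebra $\mathcal R$ defines an analytic space $\XX$ of pure
dimension $n+1$, with a function $s$ and a map $q=x/s^M$ to $\C^N$. The
function $s$ is not a zero divisor, and its zero fibre is the reduced
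space $T$. Over a bounded part of $\C^N$ and for small $|s|$, the map
$(q,s)$ is proper with finite fibres. For $s\ne0$, $q$ identifies the
fibre $\XX_s$ with $s^{-M}X$; let $d_s$ be its inner metric.

\emph{Step 1: the Milnor fibre of $s$ at any $y\in T$ is nonempty and
connected.} This is the analogue of Bosch's theorem on formal fibres
\cite{Bo}. By L\^e's fibration theorem \cite{Le}, $s$ fibres a small ball
about $y$ over a small punctured disk, and passing to a smaller ball
induces a homotopy equivalence of fibres. The fibre is nonempty since $s$
is not a zero divisor. Make a base change $s=u^e$ which kills the
monodromy on the components of the fibre. Each component then gives a
component of $\{u\ne0\}$ accumulating at $y$. Let $\chi$ be the indicator
function of one of them.

In the new local ring at $y$, the element $u$ is not a zero divisor and
the quotient by $u$ is reduced, so the ring is reduced. The closures of
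$\{\chi=0\}$ and $\{\chi=1\}$ are unions of irreducible components and
meet only in $\{u=0\}$. By the Nullstellensatz, $f=u^k\chi$ is
holomorphic for some $k\ge0$, which we take minimal. If $k>0$, then
$f^2=u^kf$ forces $f\in(u)$, contradicting minimality. So $\chi$ is
holomorphic at $y$, hence constant near $y$, and there is only one
component.

\emph{Step 2: if $y_s,y_s'\in\XX_s$ tend to $y,y'\in T$, then
$\limsup d_s(y_s,y_s')\le d_T(y,y')$.} We use the following theorem
\cite{KO}: for $\eta>0$, a bounded subanalytic set is a finite union of
subanalytic pieces, in each of which any two points are joined by an arc
of length at most $1+\eta$ times their distance. Applied to $X$, it shows
that a connected subset of $X$ of diameter $\delta$ has $d_X$--diameter
at most $C\delta$. This estimate is invariant under scaling. So by Step
1, the upper limit $d^+(y,y')$ does not depend on the choice of $y_s$ and
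$y'_s$, and it tends to zero as $y'\to y$. Hence $d^+$ is a continuous
pseudometric on the connected space $T$.

Let $T^\circ$ be the dense open set where $T$ is smooth and $q$ is an
immersion. Along it $s$ is a submersion, so paths in $T^\circ$ deform
into $\XX_s$ with converging lengths. Let $\gamma$ be a path in $T$ from
$y$ to $y'$. Cut a large bounded part of $T^\circ$ into finitely many
subanalytic sets on which $q$ is a homeomorphism onto its image, and
apply \cite{KO} to the images. Taking closures, we cover $\gamma$ by
finitely many closed sets on each of which
$d^+(y_1,y_2)\le(1+\eta)|q(y_1)-q(y_2)|$. Using last exit times, choose
points in order along $\gamma$, from $y$ to $y'$, with consecutive ones
in the same closed set. This gives
$d^+(y,y')\le(1+\eta)\operatorname{length}(q\circ\gamma)$, so
$d^+\le d_T$.

\emph{Step 3: $\liminf d_s(y_s,y_s')\ge d_T(y,y')$.} Take almost shortest
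paths $\gamma_s\colon[0,1]\to\XX_s$ such that $q\circ\gamma_s$ has
constant speed. They stay in a compact set. There, connected sets with
small image under the finite map $(q,s)$ are uniformly small. So the
$\gamma_s$ are equicontinuous. Their limits are paths in $T$ from $y$ to
$y'$, and length is lower semicontinuous.

Thus $\XX_s\to T$ and $d_s\to d_T$, uniformly on compact sets. Balls of
fixed $d_s$--radius about the origin stay in a compact set, so the
convergence follows. The last assertion is Theorem \ref{th:main}.
\end{proof}

The variety $T$ can often be read off from equations. Give the
coordinates $x_k$ rational weights $\omega_k\ge1$. Let $\ord_\omega$ be
the induced order function on $\OO$. Its graded ring $G_\omega$ is the
quotient of $\C[x]$ by the weighted initial ideal of $X$.

\begin{proposition}\label{pr:weights}
Suppose that the coordinates of weight $1$ have no common zero on
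$\Spec G_\omega$ other than the origin. Then $\rho$ is at least the
number of components of $\Spec G_\omega$. If $G_\omega$ is reduced, then
$T=\Spec G_\omega$.
\end{proposition}

\begin{proof}
Let $\lambda=\min_k\bar v(x_k)/\omega_k$, so that
$\bar v\ge\lambda\ord_\omega$, and let $k$ attain the minimum. By
hypothesis there is a relation $x_k^e=\sum_{\omega_l=1}x_lh_l+h_0$ with
$\ord_\omega h_l\ge e\omega_k-1$ and $\ord_\omega h_0>e\omega_k$. If
$\lambda<1$, each term on the right has
$\bar v>\lambda e\omega_k=\bar v(x_k^e)$, which is impossible. So
$\ord_\mm\le\ord_\omega\le\bar v$, and therefore
$\bar v(f)=\lim_e\ord_\omega(f^e)/e$. It follows that the kernel of the
natural map $G_\omega\to G$ is the nilradical, and that
$\ord_\omega=\bar v$ if $G_\omega$ is reduced. The image contains the
components of $q$, so $T\to\Spec G_\omega$ is finite and surjective.
\end{proof}

\section{Weighted homogeneous singularities}

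\begin{theorem}\label{th:wh}
Let $X=\{f(x,y,z)=0\}$ be weighted homogeneous with weights
$w_1\ge w_2\ge w_3$ and with an isolated singular point at $0$. Then $X$
has a separating set if and only if either the set $T_0X$ is reducible,
or $w_2>w_3$ and the set $X\cap\{z=0\}$ is reducible.
\end{theorem}

\begin{proof}
Sufficiency is \cite[Theorems 3.1 and 5.5]{BFN}. Suppose that neither
condition holds. We find weights as in Proposition \ref{pr:weights} for
which $G_\omega$ is a domain, so that $\rho=1$.

The singularity is isolated, so $f$ contains a monomial $x^k$, $x^{k-1}y$
or $x^{k-1}z$. The weighted degree $d$ of $f$ then exceeds $(k-1)w_1$, so
this monomial belongs to the lowest homogeneous part $f_k$ of $f$. By
assumption $f_k$ is a power of an irreducible form. If $f_k$ is reduced,
take all weights equal to $1$.

Otherwise $f_k$ is singular at all its zeros, so it cannot vanish on the
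$x$--axis. Hence $f$ contains $x^k$, $d=kw_1$, and $f_k$ is the
restriction of $f$ to the subspace of the variables of weight $w_1$. The
derivatives of $f$ in the other variables vanish on this subspace, as
their degrees are not divisible by $w_1$. A nontrivial zero of $f_k$ in
the subspace would thus be a singular point of $X$. So $w_1>w_2$.

Take the weights $(w_1/w_2,1,1)$. If $w_2=w_3$, the initial form is $f$,
which is irreducible. If $w_2>w_3$, put $\delta=1-w_3/w_2$. A monomial of
$f$ of degree $c$ in $z$ has weight $d/w_2+c\delta$. So the initial form
is $f(x,y,0)=P^e$, with $P$ irreducible by assumption, and we are done if
$e=1$.

If $e\ge2$, write $f=P^e+zh(x,y)+z^2(\cdots)$. Then $P$ does not divide
$h$, since the singularity is isolated. Embed $X$ in $\C^4$ using the
extra coordinate $u=P(x,y)$, with weight $(d/w_2+\delta)/e$. The two
equations have initial forms $P$ and $u^e+zh$. These form a regular
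sequence, so $G_\omega=A[z,u]/(u^e+zh)$ with $A=\C[x,y]/(P)$. Here
$y=z=0$ forces $x=u=0$. The ring $G_\omega$ is free over $A[z]$, so it
embeds in its localization $A[1/h][u]$, which is a domain.
\end{proof}

\begin{theorem}
Let $X=\{x_0^{p_0}+\dots+x_n^{p_n}=0\}$ with $2\le p_0\le\dots\le p_n$.
If $p_1=p_2$ then $\rho=1$. If $p_1<p_2$ then $\rho=\gcd(p_0,p_1)$, and
$\varphi_{ij}=r^{2n-2+p_2/p_1}$ for all $i\ne j$.
\end{theorem}

\begin{proof}
For the weights $(p_1/p_0,1,\dots,1)$, the initial form is the sum of the
$x_k^{p_k}$ with $p_k\le p_1$. It is reduced, and it is irreducible if it
has three or more terms. So Proposition \ref{pr:weights} gives $\rho$.

Let $c=p_2/p_1>1$. Take a toric resolution, with $D$ cut out by the toric
boundary, and let $x^\ast$ be a local monomial generator of the ideal
$(x_0^{p_0},\dots,x_n^{p_n})$. The logarithmic $1$--forms are generated
by the $dx_k/x_k$, subject to the single relation
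$\sum p_k(x_k^{p_k}/x^\ast)\,dx_k/x_k=0$. So $\fa$ and $\fb$ are
generated by monomials. Along a divisor with weight vector $v$ their
orders are
$$\min_{I,\ k\notin I}\Bigl(\sum_{l\in I}v_l+p_kv_k-\min_lp_lv_l\Bigr),
\qquad |I|=n\ \text{ and }\ |I|=n-1\ \text{ respectively.}$$
Refine the fan so that these functions and $\min v_l$ are linear on each
cone, and so that the rays through $v(t)=(tp_1/p_0,t,1,\dots,1)$,
$1\le t\le c$, form a union of cones. The divisors $D_1,\dots,D_\rho$ are
the components of the smooth divisor belonging to $v(1)$, so the
resolution is adapted.

At $v(t)$ we get $\sigma=2n-2+t$. The divisors with $t<c$ form $\rho$
chains, which join $D_1,\dots,D_\rho$ to the irreducible divisor of
$v(c)$. So $\varphi_{ij}\gtrsim r^{2n-2+c}$.

On the part of $E$ where $x_k^{p_k}/x^\ast=0$ for all $k\ge2$, the
function $x_0^{p_0/\rho}/x_1^{p_1/\rho}$ is a locally constant root of
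$-1$, with different values on $D_i$ and $D_j$. So a path from $D_i$ to
$D_j$ contains a point $p$ where $x_k^{p_k}/x^\ast$ is a unit for some
$k\ge2$. Consider a component of $E$ through $p$, and normalize its
vector by $\min v_l=1$. Then $\min p_lv_l=p_kv_k\ge p_2$, so
$v_0,v_1\ge c$. Therefore $a/m\ge n-1+c$ and $b/m\ge n-1$. Equality in
the second forces $v_2=\dots=v_n=1$, and equality in the first then
forces $v=v(c)$. Hence $\varphi_p\lesssim r^{2n-2+c}$.
\end{proof}

\begin{example}
The behavior of the Brian\c con--Speder family found in
\cite[Theorem 4.1]{BFN} occurs in every dimension $n\ge2$. For small $t$
consider the $\mu$--constant family
$$x^5+txy^6+y^7z+z^{15}+u_1^{15}+\dots+u_{n-2}^{15}=0.$$
Give $x$ weight $3/2$ if $t\ne0$ and $8/5$ if $t=0$, and give the other
variables weight $1$. The metric tangent cone is $\{x(x^4+ty^6)=0\}$ for
$t\ne0$ and $\{x^5+y^7z=0\}$ for $t=0$. So $\rho$ drops from $3$ to $1$
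at $t=0$.
\end{example}

\begin{example}\label{ex:log}
Let $X=\{x(y^5+z^5)=w^7\}\subset\C^4$, and write
$y^5+z^5=\ell_1\cdots\ell_5$ with $\ell_k$ linear. The tangent cone is
reduced, so $\rho=6$. Let $F_k$ correspond to $\{\ell_k=0\}$ for $k\le5$,
and $F_6$ to $\{x=0\}$. We claim that
$$\varphi_{k6}=r^{11/2}\,|\log r|.$$

Blow up $\{y=z=0\}$ in $\C^3_{y,z,w}$. The divisor
$\{w\ell_1\cdots\ell_5=0\}$ then has normal crossings, and its cone
complex consists of five $3$--dimensional cones with a common face. On
the $k$--th cone let $\omega$, $t$, $t'$ be the orders of $w$, of
$\ell_l$ (any $l\ne k$) and of $\ell_k$. Then $t\le t'$, and $x$ has
order $\xi=7\omega-4t-t'$. Take a regular subdivision on each cone of
which $0,\omega,t,t',\xi$ are totally ordered, and remove the divisors
with $\xi<0$. This gives a resolution of $X$.

At a general point of any stratum, any three of the logarithmic
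differentials of $w,\ell_l,\ell_k,x$ are independent. So $\fa$ and $\fb$
are essentially monomial, and $m$, $b$, $a$ are the sums of the one, two,
three smallest of $\omega,t,t',\xi$. The divisors $D_6$ and $D_k$ have
$(\omega,t,t')=(1,1,1)$ and $(1,1,2)$. They lie on opposite sides of the
wall $\xi=t'$, and the resolution is adapted.

A path from $D_6$ to $D_k$ contains a point lying only on divisors of the
wall, and there are at most two of these. On the wall,
$a+b=2\omega+2t+t'=11\omega/2$ and $m\le\omega$. Hence
$\varphi_{k6}\lesssim r^{11/2}|\log r|$.

Conversely, in the slice $\omega=1$ consider the triangles
$\{1\le t\le t'\le\xi\}$ and $\{1\le t\le\xi\le t'\}$. Their apexes
correspond to $D_6$ and $D_k$, and their common base joins
$(t,t')=(1,\frac32)$ to $(\frac76,\frac76)$. On each triangle $\sigma$ is
affine, with value $5$ at the apex and $11/2$ on the base. An edge of the
subdivision lying in the base gives a curve in $E$ on which
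$\varphi_p\gtrsim r^{11/2}|\log r|$. This curve meets a divisor with
$\sigma<11/2$ from each triangle. From that divisor the apex is reached
along edges on which $\sigma$ decreases. This proves the claim, and shows
that the bound $\kappa\le n-2$ is attained for $n=3$.
\end{example}

\end{document}
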